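# Radiation damping for quadratic Klein–Gordon equations in two and three dimensions, without weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $(\partial_t^2-\Delta+1+V)u=u^2+\beta u^3$ in dimensions two and three, with any finite number of internal modes. Under nonresonance and Fermi golden rule conditions, we prove that every solution with small energy norm scatters. For $\beta=0$, smallness in $H^{1/2}\times H^{-1/2}$ suffices. No spatial decay or symmetry of the data is assumed. For localized data in three dimensions we also prove decay rates, with exact asymptotics for a single mode of arbitrarily small frequency.

## 1. Introduction

Let $d\in\{2,3\}$, $\beta\in\mathbb R$, and let $V\in\mathcal S(\mathbb R^d)$ be real. Put $H=-\Delta+1+V$. We consider real solutions of
$$\partial_t^2u+Hu=f(u):=u^2+\beta u^3 .\tag{1}$$
Write $U=(u,\partial_tu)$, $\mathcal H^s=H^s\times H^{s-1}$ and $AU=(U_2,-HU_1)$. The operator $A$ with $V=0$ is denoted $A_0$. The projections onto the discrete and continuous subspaces of $H$ are $P_d$ and $P_c$.

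### Previous results

Radiation damping goes back to Sigal and to Soffer–Weinstein [SW]. For nonlinearities of at least cubic order in $d=3$, Bambusi–Cuccagna [BC] proved scattering in the energy space with any number of modes. Lei–Liu–Yang [LLY] found sharp rates for the cubic equation with localized data. Fan [F] treated the cubic equation in $d=2$, with localized data and one mode of frequency above $1/5$.

For $f=u^2$, the best result I know is that of Léger–Pusateri [LP], complemented in [LP2]. They take $d=3$, one mode of frequency $\lambda\in(1/2,1)$, and data of size $\varepsilon$ in a norm involving a weight, $W^{3,1}$ and $10^6$ derivatives. They prove:

- decay $t^{-1/2}$ for the mode and $t^{-1}$ for the radiation;
- a Sobolev bound $\varepsilon^{1-\delta}$;
- scattering at a rate $t^{-\delta'}$ with $\delta'$ small;
- growth of a weighted norm.

In $d=2$, a quadratic system with an internal mode is treated in [LPPSS], for equivariant data in weighted spaces. For $V=0$, where there are no modes, Schottdorf [Sc] proved scattering for small data in $\mathcal H^{1/2}$.

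### Hypotheses

**(H1)** The equation $(-\Delta+V)\psi=0$ has no nonzero solution that is bounded (if $d=2$) or tends to zero at infinity (if $d=3$). The eigenvalues of $H$, listed with multiplicity, are $\omega_1^2,\dots,\omega_n^2$ with $0<\omega_j<1$.

Fix real orthonormal eigenfunctions $\phi_j\in\mathcal S$ and put $L=\sqrt H$.

**(H2)** For every $\mu\in\mathbb N_0^n$ with $|\mu|\ge2$, we have $\omega\cdot\mu\notin\{1,\omega_1,\dots,\omega_n\}$.

Let $\mathcal K$ be the finite set of minimal elements of $\{\mu:\omega\cdot\mu>1\}$ for the componentwise order. In Section 4 a finite recursion defines a polynomial map
$$\Phi:\mathbb C^n\to\mathcal S\times\mathcal S,\qquad \Phi(z)=2\operatorname{Re}\sum_j z_j(1,i\omega_j)\phi_j+O(|z|^2),$$
and functions $g_\mu\in P_c\mathcal S$ for $\mu\in\mathcal K$. The Fermi golden rule condition is the following.

**(H3)** For each $\kappa\in\omega\cdot\mathcal K$, we have $\langle\delta(L-\kappa)g,g\rangle>0$ whenever $g=\sum_{\mu\in\mathcal K,\ \omega\cdot\mu=\kappa}a_\mu g_\mu$ with complex $a_\mu$ not all zero.

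If all $\omega_j>1/2$, then (H2) is automatic and $\sum z^\mu g_\mu=P_c(\sum z_j\phi_j)^2$. For $d=3$, $n=1$ and $\omega_1>1/2$, the hypotheses are therefore exactly those of [LP].

### Results

Put $s_0=1/2$ if $\beta=0$, and $s_0=1$ otherwise.

**Theorem 1.** *Let $d\in\{2,3\}$, $n\ge0$ and $s\ge s_0$, and assume (H1)–(H3). There is $\varepsilon_s>0$ with the following property. If $U_0\in\mathcal H^s$ and $\|U_0\|_{\mathcal H^{s_0}}\le\varepsilon_s$, then the solution of (1) with data $U_0$ is global, and there is $U_+=P_cU_+\in\mathcal H^s$ such that*
$$\sup_t\|U(t)\|_{\mathcal H^s}\lesssim\|U_0\|_{\mathcal H^s},\qquad \lim_{t\to+\infty}\|U(t)-e^{tA}U_+\|_{\mathcal H^s}=0 .$$
*Moreover, for $t\ge0$ we have $U=\Phi(z)+\eta$, where $z(t)\to0$ and*
$$\|\eta_1\|_{L^4_{t,x}}+\sum_{\mu\in\mathcal K}\|z^\mu\|_{L^2_t}\lesssim\|U_0\|_{\mathcal H^{s_0}} .$$

For $n\ge1$, let $N\ge2$ be the least integer with $N\min_j\omega_j>1$, and set
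$$\alpha=\frac1{2N-2},\qquad T_*=\varepsilon^{-(2N-2)},\qquad h(t)=(T_*+t)^{-\alpha}.$$

**Theorem 2.** *Let $d=3$ and $n\ge1$, and assume (H1)–(H3). Suppose $\|U_0\|_{\mathcal H^{1000N}}+\|U_0\|_{L^1}\le\varepsilon$ with $\varepsilon$ small.*

*(a) For $t\ge0$,*
$$\|U(t)\|_{W^{2,\infty}}+\|U(t)-e^{tA}U_+\|_{\mathcal H^1}\lesssim h(t).$$

*(b) Let $n=1$. Write $\lambda=\omega_1$, $\kappa=N\lambda$, $g=g_N$ and $\gamma=\frac{\pi}{2\lambda^2}\langle\delta(L-\kappa)g,g\rangle$. Suppose $\|P_dU_0\|_{\mathcal H^1}\ge c_0\varepsilon$, with $\varepsilon$ small depending on $c_0>0$. Then*
$$|z(t)|=\big(|z(0)|^{2-2N}+(N-1)\gamma t\big)^{-\alpha}\big(1+O(h(t)^{1/24})\big),\tag{2}$$
$$\big\|\eta(t)-2\operatorname{Re}\big[z(t)^N(1,i\kappa)(H-\kappa^2+i0)^{-1}g\big]\big\|_{W^{2,\infty}}\lesssim\varepsilon\langle t\rangle^{-5/4}+h(t)^{N+1/24},\tag{3}$$
$$\|P_cU(t)-e^{tA}U_+\|_{\mathcal H^1}\approx t^{-\alpha}\qquad(t\ge T_*).\tag{4}$$

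**What is new.** Theorem 1 removes all localization of the data from the damping and scattering statements of [LP], and lowers the regularity to $H^{1/2}$. It improves $\varepsilon^{1-\delta}$ to $\varepsilon$. It allows several modes, degenerate modes and small frequencies, and it also holds in dimension two. Theorem 2 extends the sharp decay law of [LP] from $N=2$ to every $N$. For $N=2$ it replaces $t^{-\delta'}$ by the exact scattering rate $t^{-1/2}$ in the energy norm.

Rates are proved only for $d=3$, and their sharpness only for $n=1$. I do not revisit the weighted-norm growth in [LP].

**Method.** The main tool is Lemma 5, a Lorentz-invariant space-time form of Shatah's normal form [Sh], related to the modulation argument of [Sc]. It needs only $v\in L^4_{t,x}$ and $(\Box+1)v\in L^2_{t,x}$. By local energy decay, the potential term and the forcing by the modes lie in $L^2_{t,x}$. No multilinear distorted Fourier analysis is therefore needed. Passing between the flat and perturbed flows by local energy decay also appears in [LPPSS]. Section 4 follows the refined profile method of Cuccagna and Maeda; see [CMS].

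## 2. Linear estimates

We use the following published results. Fix a large $\sigma$.

**(F1)** For $d=2,3$, $\|e^{it\langle\nabla\rangle}\psi\|_{L^4_{t,x}}\lesssim\|\psi\|_{H^{1/2}}$ [St]. For $d=3$ and $2\le q<\infty$,
$$\|e^{it\langle\nabla\rangle}\psi\|_{L^q}\lesssim\langle t\rangle^{-3(1/2-1/q)}\|\psi\|_{W^{3,q'}}.$$
See [Br]; for $|t|\le1$ this is Sobolev embedding.

**(F2)** Under (H1), the wave operator $\mathcal W$ and its adjoint are bounded on $L^p$ for $1<p<\infty$, and $F(H)P_c=\mathcal WF(1-\Delta)\mathcal W^*$ [Y, JY].

**(F3)** Under (H1), the operator $\langle x\rangle^{-\sigma}(H-\zeta)^{-1}P_c\langle x\rangle^{-\sigma}$ on $L^2$ extends continuously to each closed half-plane $\pm\operatorname{Im}\zeta\ge0$. Its norm is $O(\langle\zeta\rangle^{-1/2})$, and its boundary values are $C^1$ on $(1,\infty)$ [Ag, JK, JN].

The bounds in (F2) extend to $W^{r,p}$ for $r\ge0$, and those in (F3) to $H^r$ for all real $r$. This follows by commuting with powers of $H$, elliptic regularity, duality and interpolation. Likewise $\|L^r\psi\|_2\approx\|\psi\|_{H^r}$. We write
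$$\mathcal R(\tau)=(H-(\tau-i0)^2)^{-1}P_c .$$

For $r\ge0$, on a time interval, define
$$\|U\|_{X^r}=\|U\|_{L^\infty\mathcal H^{r+1/2}}+\|U_1\|_{L^4W^{r,4}}+\|\langle x\rangle^{-\sigma}U\|_{L^2\mathcal H^r}.$$

**Lemma 3.** *If $U=P_cU$ solves $\dot U=AU+P_c[F+(0,G)]$ on $[0,T]$, then, uniformly in $T$,*
$$\|U\|_{X^r}\lesssim\|U(0)\|_{\mathcal H^{r+1/2}}+\|\langle x\rangle^\sigma F\|_{L^2\mathcal H^{r+1}}+\|G\|_{L^{4/3}W^{r,4/3}} .$$

*Proof.* By (F1) and (F2), $\|e^{\pm itL}P_c\psi\|_{L^4W^{r,4}}\lesssim\|\psi\|_{H^{r+1/2}}$.

The spectral density of $LP_c$ is $-\frac{2\tau}\pi\operatorname{Im}\mathcal R(\tau)$. By (F3) it is uniformly bounded between the weights. Kato's smoothing theorem [K] gives
$$\|\langle x\rangle^{-\sigma}e^{\pm itL}P_c\psi\|_{L^2H^j}\lesssim\|\psi\|_{H^j}$$
for $j=0$, and hence for all real $j$ as above. This proves the homogeneous estimate.

The dual estimates bound $\int e^{-tA}P_c[F+(0,G)]\,dt$ in $\mathcal H^{r+1/2}$. The Christ–Kiselev lemma [CK] then gives every retarded estimate except the $L^2_t\to L^2_t$ one.

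For that one use Plancherel in time. The retarded solution with source $P_cF$ satisfies
$$\hat U_1=\mathcal R(\tau)(\hat F_2+i\tau\hat F_1),\qquad \hat U_2=\mathcal R(\tau)(i\tau\hat F_2-H\hat F_1),$$
and $\langle\tau\rangle\mathcal R(\tau)$ is uniformly bounded between the weights. ∎

The fractional Leibniz rule [GO] gives
$$\begin{aligned}\|v^2\|_{L^2H^r}&\lesssim\|v\|_{L^4_{t,x}}\|v\|_{L^4W^{r,4}},\\ \|v^3\|_{L^2H^r}+\|v^3\|_{L^{4/3}W^{r,4/3}}&\lesssim\|v\|^2_{L^4_{t,x}\cap L^8_{t,x}}\|v\|_{L^4W^{r,4}}.\end{aligned}\tag{5}$$
Also $L^\infty H^1\cap L^4W^{1/2,4}\subset L^\infty L^6\cap L^4L^{12}\subset L^8_{t,x}$.

Put $r_0=s_0-1/2$. By (5) and the free Strichartz estimate, the usual contraction argument gives a unique local solution with $U\in C\mathcal H^{s_0}$ and $u\in L^4W^{r_0,4}$. Its lifespan depends only on $\|U_0\|_{\mathcal H^{s_0}}$, because placing $f(u)-Vu$ in $L^1_t$ gains $T^{1/2}$. Higher regularity persists, again by (5).

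## 3. A space-time normal form

Let $\mathcal P=\partial_t^2-\Delta+1$, with symbol $p=\langle\xi\rangle^2-\tau^2$. Put
$$\Lambda=1+\langle\xi\rangle\big||\tau|-\langle\xi\rangle\big|,\qquad\|w\|_{Y^r}=\|\Lambda\langle\xi\rangle^r\hat w\|_{L^2_{\tau,\xi}} .$$
Fix a real $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. Let $K$ be the space-time Fourier multiplier with symbol $(1-\chi(p))/p$.

**Lemma 4.** *The maps $K:L^2H^r\to Y^r$ and $\partial_tK:L^2H^r\to Y^{r-1}$ are bounded, and*
$$Y^r\subset L^2H^r\cap L^4W^{r,4}\cap C_0(\mathbb R;H^{r+1/2}).$$

*Proof.* Since $|p|=\big||\tau|-\langle\xi\rangle\big|(|\tau|+\langle\xi\rangle)$, we have
$$\langle p\rangle^{-1}\lesssim\Lambda^{-1},\qquad|\tau|\langle p\rangle^{-1}\lesssim\langle\xi\rangle\Lambda^{-1}.\tag{6}$$
For the second bound, separate $|\tau|\le2\langle\xi\rangle$ from $|\tau|>2\langle\xi\rangle$. This gives the mapping properties.

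The embedding in $C_0H^{r+1/2}$ follows from $\int\Lambda^{-2}d\tau\lesssim\langle\xi\rangle^{-1}$, Cauchy–Schwarz and density.

For the $L^4$ bound take $r=0$. Suppose first that $\hat w$ is supported in $\tau\ge0$, $\langle\xi\rangle\approx2^j$. Then $w$ is a constant multiple of $\int e^{it\tau'}e^{it\langle\nabla\rangle}w_{\tau'}\,d\tau'$, where $\hat w_{\tau'}(\xi)=\hat w(\tau'+\langle\xi\rangle,\xi)$. By (F1) and Cauchy–Schwarz,
$$\|w\|_{L^4}\lesssim2^{j/2}\int\|w_{\tau'}\|_2\,d\tau'\lesssim\Big(\int(1+2^j|\tau'|)^2\|w_{\tau'}\|_2^2\,d\tau'\Big)^{1/2}\approx\|w\|_{Y^0}.$$
The case $\tau\le0$ is the same. Sum using the Littlewood–Paley inequality $\|w\|_4^2\lesssim\sum_j\|w_j\|_4^2$. ∎

**Lemma 5.** *Let $r\ge0$. Suppose $\mathcal Pv=F_2+\partial_tF_1$ on $\mathbb R^{1+d}$, with*
$$B_r:=\|v\|_{L^4W^{r,4}}+\|F\|_{L^2\mathcal H^{r+1}}<\infty.$$
*Set*
$$b=K(F_2+\partial_tF_1),\quad a=v-b,\quad w=K(a^2),\quad G=b(v+a),\quad\vec w=(w,\partial_tw).$$
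*Then $v^2=\mathcal Pw+G$, and*
$$\|\vec w\|_{X^r}+\|G\|_{L^{4/3}W^{r,4/3}}\lesssim B_0B_r .$$
*Moreover $\vec w(t)\to0$ in $\mathcal H^{r+1/2}$ as $|t|\to\infty$.*

*Proof.* By Lemma 4, $\|b\|_{Y^r}\lesssim B_r$. Hence $\|b\|_{L^2H^r}+\|a\|_{L^4W^{r,4}}\lesssim B_r$, and likewise with $r=0$. The Leibniz rule gives the bound for $G$, and also $\|a^2\|_{L^2H^r}\lesssim B_0B_r$. Lemma 4 then gives the claims about $\vec w$.

Since $v^2=a^2+G$, it remains to prove that $\mathcal Pw=a^2$, that is, $\chi(p)\widehat{a^2}=0$. The distribution $\hat a=\chi(p)\hat v$ is supported where $\tau^2-|\xi|^2\in[\frac12,\frac32]$. Take two such points, with $\tau^2-|\xi|^2=m^2$ and $\tau'^2-|\xi'|^2=m'^2$. The reverse Cauchy–Schwarz inequality gives $|\tau\tau'-\xi\cdot\xi'|\ge mm'$. Therefore $(\tau+\tau')^2-|\xi+\xi'|^2$ is either at least $(m+m')^2\ge2$, or at most $(m-m')^2\le2-\sqrt3$. In both cases $|p|>\frac12$ at the sum of the two points.

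If $\hat a$ has compact support, this proves the claim. In general, approximate $a$ in $L^4$ by smooth frequency truncations; their squares converge to $a^2$ in $L^2$. ∎

## 4. The internal modes

Throughout, $|z|$ is small and
$$\rho(z)=\sum_{\mu\in\mathcal K}|z^\mu|.$$
Since $\mathcal K$ contains a pure power of each variable, $|z|^N\lesssim\rho\lesssim|z|^2$. Bounds $O(\cdot)$ for Schwartz-valued functions hold in every Schwartz seminorm.

### The profile

For $m=(\mu,\nu)$ write $z^m=z^\mu\bar z^\nu$ and $\omega(m)=\omega\cdot(\mu-\nu)$. Call $m$ *negligible* if $\mu+\ν$ is componentwise at least, and not equal to, some element of $\mathcal K$. In that case $|z^m|\lesssim|z|\rho$.

There are finitely many other $m$. By minimality and (H2), each of them either equals $(\mu,0)$ or $(0,\mu)$ with $\mu\in\mathcal K$, or satisfies $\omega\cdot\mu<1$ and $\omega\cdot\nu<1$. In the latter case $|\omega(m)|<1$.

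With sums over non-negligible $m$ of degree at least $2$, we seek
$$\Phi_1=\sum_j(z_j+\bar z_j)\phi_j+\sum_mz^m\psi_m,\qquad Z_j=i\omega_jz_j+\sum_{\omega(m)=\omega_j}c_{jm}z^m .$$
Put
$$\mathcal D=\sum_j(Z_j\partial_{z_j}+\bar Z_j\partial_{\bar z_j}),\qquad\Phi=(\Phi_1,\mathcal D\Phi_1),\qquad R=f(\Phi_1)-H\Phi_1-\mathcal D^2\Phi_1 .$$
The linear part of $R$ vanishes. For $\omega(m)\ge0$, the coefficient of $z^m$ in $R$ is
$$F_m-(H-\omega(m)^2)\psi_m-2i\omega(m)\sum_{j:\ \omega_j=\omega(m)}c_{jm}\phi_j,$$
where $F_m\in\mathcal S$ depends only on coefficients of lower degree. We choose the coefficients by induction on the degree.

- If $0\le\omega(m)<1$, choose the $c_{jm}$ to cancel the component of $F_m$ in $\ker(H-\omega(m)^2)$. Then choose $\psi_m$ orthogonal to that kernel so that the coefficient vanishes. It is Schwartz because $\omega(m)^2<1$ and $V\in\mathcal S$.
- If $m=(\mu,0)$ with $\mu\in\mathcal K$, put $\psi_m=(H-\omega(m)^2)^{-1}P_dF_m$. The coefficient that remains is $g_\mu:=P_cF_m$.
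- If $\omega(m)<0$, put $\psi_{(\mu,\nu)}=\overline{\psi_{(\nu,\mu)}}$.

The resulting $\Phi_1$ is real. Define
$$S_\kappa=\sum_{\mu\in\mathcal K,\ \omega\cdot\mu=\kappa}z^\mu g_\mu,\qquad S=2\operatorname{Re}\sum_\kappa S_\kappa,\qquad S^\sharp=2\operatorname{Re}\sum_\kappa i\kappa S_\kappa .$$

By (H2), every nonlinear monomial $z^{\mu'}\bar z^{\nu'}$ of $Z_j$ has $\nu'\ne0$, and so $\omega\cdot\mu'>\omega_j$. Suppose $\omega\cdot(\mu+\nu)>1$, and replace one factor $z_j$ or $\bar z_j$ of $z^m$ by such a monomial or its conjugate. The result is negligible, because its total exponent has $\omega$-weight above $1$ even without $\nu'$. Hence
$$\mathcal Dz^m=i\omega(m)z^m+O(|z|\rho)\qquad\text{if }\omega\cdot(\mu+\nu)>1.\tag{7}$$
Consequently, with primes denoting real derivatives in $z$,
$$R=S+O(|z|\rho),\qquad\mathcal DR=S^\sharp+O(|z|\rho),\qquad R'=O(|z|).\tag{8}$$

### Modulation

Let $\mathcal X(U)=AU+(0,f(U_1))$ and $\Omega(U,Y)=\int(U_1Y_2-U_2Y_1)$. The energy
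$$E(U)=\int\Big(\tfrac12U_2^2+\tfrac12U_1HU_1-\tfrac13U_1^3-\tfrac\beta4U_1^4\Big)$$
satisfies $E'(U)Y=\Omega(\mathcal X(U),Y)$. We use it only on Schwartz functions. With $\mathbf R=(0,R)$, the construction gives
$$\mathcal X(\Phi)=\Phi'Z+\mathbf R.\tag{9}$$

The map $\Phi'(0)$ is an isomorphism onto the range of $P_d$, where $\Omega$ is nondegenerate. By the implicit function theorem, every small $U\in\mathcal H^{s_0}$ decomposes as
$$U=\Phi(z)+\eta,\qquad\Omega(\eta,\Phi'(z)\xi)=0\quad\text{for all }\xi\in\mathbb C^n,\tag{10}$$
with $|z|+\|\eta\|_{\mathcal H^s}\approx\|U\|_{\mathcal H^s}$. The coordinate $z$ is a smooth function of finitely many pairings of $U$ with Schwartz functions. Thus $z(t)$ is $C^1$ along a small solution. Put
$$\theta=\dot z-Z(z),\qquad\ell=\|\langle x\rangle^{-\sigma}\eta\|_{\mathcal H^0}+|\beta|\,\|\eta_1\|_{L^4}^2,\qquad\eta^{\rm out}=2\operatorname{Re}\sum_\kappa(1,i\kappa)\mathcal R(\kappa)S_\kappa .$$
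Note that $\ell\lesssim\|\eta\|_{\mathcal H^{s_0}}$ is small. By (H3),
$$Q(z):=\pi\sum_\kappa\langle\delta(L-\kappa)S_\kappa,S_\kappa\rangle\approx\rho^2 .$$

**Lemma 6.** *Along a small solution, $P_d\eta=O(|z|\ell)$ and*
$$|\theta|\lesssim|z|(\rho+\ell)+\ell^2,\qquad\big|\tfrac d{dt}z^\mu-i(\omega\cdot\mu)z^\mu\big|\lesssim|z|(\rho+\ell)\quad(\mu\in\mathcal K).\tag{11}$$
*There is a real polynomial $\mathcal E(z)=2\sum\omega_j^2|z_j|^2+O(|z|^3)$ such that*
$$\big|\tfrac d{dt}\mathcal E(z)+Q(z)\big|\lesssim\rho\,\|\langle x\rangle^{-\sigma}(\eta_1-\eta_1^{\rm out})\|_2+|z|(\rho^2+\ell^2).\tag{12}$$

*Proof.* The bound for $P_d\eta$ follows from (10) and $\Phi'(z)-\Phi'(0)=O(|z|)$. By (9),
$$\Phi'\theta+\dot\eta=\mathbf R+\mathcal X'(\Phi)\eta+\mathbf N,\qquad\mathbf N=\big(0,(1+3\beta\Phi_1)\eta_1^2+\beta\eta_1^3\big).\tag{13}$$
We pair (13) with $\Phi'\xi$ and use three identities. The first is the time derivative of (10), the second is the symmetry of $H-f'(\Phi_1)$, and the third is the derivative of (9):
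$$\begin{aligned}\Omega(\dot\eta,\Phi'\xi)&=-\Omega(\eta,\Phi''(Z+\theta,\xi)),\\ \Omega(\mathcal X'(\Phi)\eta,Y)&=-\Omega(\eta,\mathcal X'(\Phi)Y),\\ \mathcal X'(\Phi)\Phi'\xi&=\Phi''(Z,\xi)+\Phi'Z'\xi+\mathbf R'\xi .\end{aligned}$$
Together with (10), they give
$$\Omega(\Phi'\theta,\Phi'\xi)=\Omega(\eta,\Phi''(\theta,\xi))+\Omega(\mathbf R+\mathbf N,\Phi'\xi)-\Omega(\eta,\mathbf R'\xi).\tag{14}$$
The pairing of $\mathbf N$ with a Schwartz function is $O(\ell^2)$. Since $P_dS=0$, (8) gives $\Omega(\mathbf R,\Phi'\xi)=O(|z|\rho|\xi|)$. Thus $|\theta|\lesssim\ell|\theta|+|z|(\rho+\ell)+\ell^2$, which proves the first bound in (11). The second follows from it, (7) and $|\mu|\ge2$.

Next, use (9) and then (14) with $\xi=Z$:
$$\begin{aligned}\tfrac d{dt}E(\Phi)&=\Omega(\Phi'Z+\mathbf R,\Phi'Z+\Phi'\theta)\\&=\Omega(\eta,\mathbf R'Z)-\Omega(\eta,\Phi''(\theta,Z))-\Omega(\mathbf N,\Phi'Z)+\Omega(\mathbf R,\Phi'\theta)\\&=\int\eta_1S^\sharp+O\big(|z|(\rho^2+\ell^2)\big).\end{aligned}$$
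Replacing $\eta_1$ by $\eta_1^{\rm out}$ costs the first term on the right of (12).

The integral $\int\eta_1^{\rm out}S^\sharp$ is a quadratic form in the monomials $z^\mu,\bar z^\mu$ with $\mu\in\mathcal K$. Its part of frequency zero is
$$\sum_\kappa2\kappa\operatorname{Im}\langle\mathcal R(\kappa)S_\kappa,S_\kappa\rangle=-Q.$$
Write the rest as $\sum C_mz^m$ with $\omega(m)\ne0$, and set $\mathcal E=E(\Phi)-\sum C_mz^m/(i\omega(m))$. Then (12) follows from (11). ∎

## 5. Proof of Theorem 1

By time reversal it suffices to consider $t\ge0$. Let $\varepsilon=\|U_0\|_{\mathcal H^{s_0}}$ and $r=s-1/2$. On an interval $[0,T]$ put
$$M_r=\|\eta\|_{X^r}+\|\rho\|_{L^2}+\|z\|_{L^\infty},\qquad M=M_{r_0},$$
and assume that $M$ is small. Then $\|\ell\|_{L^2\cap L^\infty}\lesssim M$. All constants below are independent of $T$.

**Step 1: the radiation.** Rewrite (13) as
$$\dot\eta=A\eta+(0,S+\eta_1^2+\beta\eta_1^3)+\Xi,\qquad\Xi=-\Phi'\theta+\big(0,R-S+f'(\Phi_1)\eta_1+3\beta\Phi_1\eta_1^2\big).$$
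By (5), (8) and (11), $\|\langle x\rangle^\sigma\Xi\|_{L^2\mathcal H^{r+1}}\lesssim MM_r$.

Extend $\eta$ continuously to $t\in\mathbb R$ by the free flow $e^{tA_0}$. Then $\dot\eta=A_0\eta+F$, where
$$F=\mathbf 1_{[0,T]}\big[(0,S-V\eta_1+f(\eta_1))+\Xi\big].$$
Thus $\mathcal P\eta_1=F_2+\partial_tF_1$. The term $V\eta_1$ is controlled by the weighted part of the $X^r$ norm. With (5) and (F1) we get
$$\|F\|_{L^2\mathcal H^{r+1}}+\|\eta_1\|_{L^4(\mathbb R;W^{r,4})}\lesssim M_r.$$
Lemma 5 gives $\eta_1^2=\mathcal Pw+G$, with $\|\vec w\|_{X^r}+\|G\|_{L^{4/3}W^{r,4/3}}\lesssim MM_r$.

Since $(\partial_t-A)\vec w=(0,\mathcal Pw+Vw)$, on $[0,T]$ we have
$$(\partial_t-A)(\eta-\vec w)=(0,S)+\mathcal F,\qquad\mathcal F=\Xi+(0,G+\beta\eta_1^3-Vw).\tag{15}$$
Hence $\eta=e^{tA}P_c\eta(0)+\eta^S+\eta^{\rm err}$, where
$$\begin{aligned}\eta^S&=\int_0^te^{(t-t')A}(0,S(t'))\,dt',\\ \eta^{\rm err}&=P_d\eta+P_c\vec w-e^{tA}P_c\vec w(0)+\int_0^te^{(t-t')A}P_c\mathcal F(t')\,dt'.\end{aligned}\tag{16}$$
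Apply Lemma 3, treating $\Xi$ and $Vw$ as weighted sources and $G+\beta\eta_1^3$ as an $L^{4/3}$ source. With Lemma 6 this gives
$$\|\eta^{\rm err}\|_{X^r}\lesssim MM_r,\qquad\|\eta\|_{X^r}\lesssim\|U_0\|_{\mathcal H^s}+\|\rho\|_{L^2}+MM_r.\tag{17}$$

**Step 2: damping.** Fix $\mu\in\mathcal K$, and put $\kappa=\omega\cdot\mu$ and $\zeta=\mathbf 1_{[0,T]}z^\mu$. The corresponding term of $\eta_1^S-\eta_1^{\rm out}$ is the restriction to $[0,T]$ of a function with time Fourier transform $\hat\zeta(\tau)(\mathcal R(\tau)-\mathcal R(\kappa))g_\mu$. By (F3),
$$\|\langle x\rangle^{-\sigma}(\mathcal R(\tau)-\mathcal R(\kappa))g_\mu\|_2\lesssim\min(1,|\tau-\kappa|).$$
Integration by parts gives
$$i(\tau-\kappa)\hat\zeta(\tau)=z^\mu(0)-e^{-i\tau T}z^\mu(T)+\int_0^Te^{-i\tau t}\big(\tfrac d{dt}-i\kappa\big)z^\mu\,dt.\tag{18}$$
The boundary terms are $O(M^2)$. By (11), the integral is $O(M^2)$ in $L^2_\tau$. Since $\min(1,|\tau-\kappa|^{-1})\in L^2\cap L^\infty$, Plancherel gives
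$$\|\langle x\rangle^{-\sigma}(\eta_1^S-\eta_1^{\rm out})\|_{L^2_{t,x}}\lesssim M^2 .$$
By Lemma 3 and (17), it follows that $\|\langle x\rangle^{-\sigma}(\eta_1-\eta_1^{\rm out})\|_{L^2_{t,x}}\lesssim\varepsilon+M^2$. Integrating (12), we obtain
$$\|z\|_{L^\infty}^2+\|\rho\|_{L^2}^2\lesssim\varepsilon^2+\varepsilon\|\rho\|_{L^2}+M^3 .$$

**Step 3: conclusion.** The last bound and (17) with $r=r_0$ give $M\lesssim\varepsilon+M^{3/2}$. By continuity in $T$, the solution is global and $M\lesssim\varepsilon$. Then (17) gives $M_r\lesssim\|U_0\|_{\mathcal H^s}$ if $\varepsilon_s$ is small. Since $|z|^N\lesssim\rho\in L^2$ and $\dot z$ is bounded, $z(t)\to0$.

Now repeat Step 1 with $T=\infty$. The source norms in (15) over $[t,\infty)$ tend to zero. By Lemma 3, $e^{-tA}P_c(\eta-\vec w)$ converges in $\mathcal H^s$ to some $U_+$. Finally $\vec w$, $\Phi(z)$ and $P_d\eta$ tend to zero in $\mathcal H^s$. ∎

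## 6. Proof of Theorem 2

Let $d=3$. We use the objects of Section 5 with $T=\infty$, and set $\rho=0$ for $t<0$. Theorem 1 gives $|z|+\|\eta\|_{\mathcal H^{1000N}}\lesssim\varepsilon$. Norms $W^{j,q}$ of pairs are taken componentwise. Put
$$k(t)=\langle t\rangle^{-5/4},\qquad D=\varepsilon k+k*\rho,\qquad c=\frac1{24N},\qquad\delta_0=\frac1{30N}.$$
Since $k*k\lesssim k$, we have
$$D\lesssim\varepsilon,\qquad k*D\lesssim D,\qquad D(t')\lesssim\langle t-t'\rangle^{5/4}D(t).\tag{19}$$
From (F1) with $q=12$ and $q=24$, (F2) and Sobolev embedding,
$$\|e^{tA}P_cY\|_{W^{2,\infty}}\lesssim k(t)\|Y\|_{W^{7,12/11}},\qquad\|e^{tA}(0,g_\mu)\|_{W^{2,\infty}}\lesssim\langle t\rangle^{-11/8}.\tag{20}$$
The first bound also holds for $e^{tA_0}$. By Gagliardo–Nirenberg, $\|\eta(0)\|_{W^{7,12/11}}\lesssim\varepsilon$.

### Pointwise bounds for the radiation

**Lemma 7.** *Let $1\le q\le\infty$ and $j\in\mathbb N_0$. Suppose $\|F(t)\|_{W^{j+10,q}}\le Y(t)$, where $Y(t')\lesssim\langle t-t'\rangle^3Y(t)$. Then*
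$$\|KF(t)\|_{W^{j,q}}+\|\partial_tKF(t)\|_{W^{j,q}}\lesssim Y(t).$$

*Proof.* The $l$-th derivative of $(1-\chi(p))/p$ in $p$ is $O(\langle p\rangle^{-1-l})$, and $|\tau|\lesssim\langle\xi\rangle\langle p\rangle$. By (6), all $(\tau,\xi)$-derivatives of order at most $6$ of the symbols of $K$ and $\partial_tK$ are $O(\langle\xi\rangle^7\Lambda^{-1})$. So the symbols of $K(1-\Delta)^{-5}$ and $\partial_tK(1-\Delta)^{-5}$ lie in $H^6(\mathbb R^4)$. By Cauchy–Schwarz, their kernels multiplied by $\langle t\rangle^3$ lie in $L^1(\mathbb R^4)$. The claim follows from Young's inequality in $x$. ∎

**Lemma 8.** *For $t\ge0$,*
$$\rho+\ell+\|\eta\|_{W^{2,\infty}}\lesssim D,\qquad\|\eta-\eta^{\rm out}\|_{W^{2,\infty}}\lesssim\varepsilon k+k*D^{1+c}.\tag{21}$$

*Proof.* Let $y=\|\eta\|_{W^{2,\infty}}$. Then $\ell\lesssim y$, and $y\lesssim\varepsilon k$ for $t\le0$. Fix $C$ with $\rho+y\le C\varepsilon$. For $\iota>0$ define
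$$B=\sup_{t\in\mathbb R}\frac{\rho+y}{D+\iota}<\infty,\qquad Y=\min\big(C\varepsilon,B(D+\iota)\big).$$
Then $\rho+y\le Y$ and $|z|\lesssim Y^{1/N}$. Also $Y$ satisfies the last inequality in (19). The constants below do not depend on $B$ or $\iota$.

Interpolation between $L^\infty$ and $W^{810N,\infty}$ gives $\|\eta\|_{W^{27,\infty}}\lesssim Y^{1-\delta_0}$. By (8) and (11),
$$\|\langle x\rangle^{\sigma+3}\Xi\|_{W^{27,\infty}}\lesssim Y^{1+1/N-\delta_0},\qquad\|F\|_{H^{27}\cap W^{27,\infty}}\lesssim Y^{1-\delta_0}.\tag{22}$$
Let $a,b$ be as in Lemma 5. Lemmas 7 and 4 give
$$\|b\|_{H^{17}\cap W^{17,\infty}}+\|a\|_{W^{17,\infty}}\lesssim Y^{1-\delta_0},\qquad\|a\|_{H^{20}}\lesssim\varepsilon .$$
Applying Lemma 7 to $a^2$, we get
$$\|\vec w\|_{W^{7,\infty}}\lesssim Y^{2-2\delta_0},\qquad\|\vec w\|_{H^7}\lesssim Y^{1-\delta_0},\qquad\|\vec w(0)\|_{W^{7,12/11}}\lesssim\varepsilon^2.\tag{23}$$
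Hölder's inequality and $\|\psi\|_{12/5}\le\|\psi\|_2^{5/6}\|\psi\|_\infty^{1/6}$ give
$$\|G\|_{W^{7,12/11}}\lesssim\|b\|_{H^7}\|\eta_1+a\|_{W^{7,12/5}}\lesssim Y^{\frac76(1-\delta_0)},\qquad\|G\|_2\lesssim Y^{2-2\delta_0}.\tag{24}$$
The same bounds hold for $\eta_1^3$, with $\eta_1^2$ in place of $b$.

The exponents $1+1/N-\delta_0$, $2-2\delta_0$ and $\frac76(1-\delta_0)$ all exceed $1+c$. Also $Y^{1+c}\lesssim k*Y^{1+c}$, because $Y$ is comparable at times within distance one. So (16) and (20) yield
$$\|\eta-\eta^S\|_{W^{2,\infty}}\lesssim\varepsilon k+k*Y^{1+c},\qquad\|\eta^S\|_{W^{2,\infty}}\lesssim k*\rho.\tag{25}$$
By (11), we also have $\rho(t)\lesssim\int_t^{t+1}\rho+\varepsilon Y(t)$. Altogether,
$$\rho+y\lesssim D+\varepsilon^cB(D+\iota).$$
Hence $B\lesssim1+\varepsilon^cB$, so $B\lesssim1$. Letting $\iota\to0$ proves the first part of (21). It also shows that (22)–(25) hold with $D$ in place of $Y$.

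It remains to compare $\eta^S$ with $\eta^{\rm out}$. Fix $\mu\in\mathcal K$, and put $\kappa=\omega\cdot\mu$ and $\zeta=z^\mu$. We have
$$(1,i\kappa)\mathcal R(\kappa)g_\mu=\int_0^\infty e^{-i\kappa t'}e^{t'A}(0,g_\mu)\,dt'.$$
By (20), the contribution of $\mu$ to $\|\eta^S-\eta^{\rm out}\|_{W^{2,\infty}}$ is therefore bounded by a constant times
$$\int_0^t\langle t'\rangle^{-11/8}\,|\zeta(t-t')-e^{-i\kappa t'}\zeta(t)|\,dt'+\langle t\rangle^{-3/8}|\zeta(t)|.$$

The difference in the integrand is $O(D(t)+D(t-t'))$. By (11) and (19), it is also $O(\langle t'\rangle^3D(t)^{1+1/N})$. The geometric mean with weights $23/24$ and $1/24$ bounds it by $\langle t'\rangle^{1/8}(D(t)+D(t-t'))^{1+c}$. So the integral is $O(k*D^{1+c})$.

The last term is $O(D^{1+c})$ if $\langle t\rangle^{-3/8}\le D^c$. Otherwise $D\le\langle t\rangle^{-9N}$. Since $|\zeta|\lesssim\min(\varepsilon^2,D)$, we then have $|\zeta|\lesssim\varepsilon D^{1/2}\lesssim\varepsilon k$. ∎

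### Proof of part (a)

The function $h$ decreases, while $(1+t)^\alpha h$ increases. In particular $\varepsilon k\lesssim\langle t\rangle^{-3/4}h$. Splitting the convolution at $t/2$ gives
$$k*(\mathbf 1_{[0,\infty)}h^j)(t)\lesssim h(t)^j\qquad(t\ge0,\ \ 0\le j\alpha<5/4).\tag{26}$$

Let $I(T)=\int_T^\infty\rho^2$. By (12) and Lemma 8, $|\dot{\mathcal E}+Q|\lesssim\varepsilon k\rho+\varepsilon^cD^2$. Integrating over $[T,\infty)$ gives
$$I(T)\lesssim|z(T)|^2+h(T)^2+\varepsilon^c\int_T^\infty D^2,\qquad|z(T)|^2\lesssim\int_T^\infty D^2.\tag{27}$$

Fix $\iota>0$. Since $I(T)\to0$, the function $I/(h^2+\iota)$ attains its maximum $B'$ at some $T_0\ge0$. Young's inequality gives
$$\|k*\rho\|_{L^2[T,\infty)}\lesssim I(T/2)^{1/2}+\langle T\rangle^{-3/4}\int_0^{T/2}\rho .$$
For $t\le T$ we have $I(t)\le B'(h(T)^2+\iota)\frac{1+T}{1+t}$. Cauchy–Schwarz on dyadic intervals then gives
$$\int_0^{T/2}\rho\lesssim\big(B'(h(T)^2+\iota)\big)^{1/2}\langle T\rangle^{1/2}\log(2+T).$$
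Therefore
$$\int_T^\infty D^2\lesssim h(T)^2+B'(h(T)^2+\iota).\tag{28}$$

If $T_0=0$, then $B'\lesssim1$ by Theorem 1. Suppose $T_0>0$, and evaluate everything at $T_0$, where $I=B'(h^2+\iota)$. By (27) and (28), $I\lesssim|z|^2+h^2$. Vanishing of the derivative at the maximum gives
$$|z|^{2N}\lesssim\rho^2=2\alpha B'h^{2N}\le2\alpha Ih^{2N-2}.$$
Thus $I\lesssim I^{1/N}h^{2-2/N}+h^2$, so $I\lesssim h^2$ and again $B'\lesssim1$.

Letting $\iota\to0$ in (28), and using (27), we obtain
$$|z(t)|+\|D\|_{L^2[t,\infty)}\lesssim h(t).\tag{29}$$
Since $\rho\lesssim h^2$, (26) gives $D\lesssim\varepsilon k+h^2$. With Lemma 8, this proves the $W^{2,\infty}$ bound in (a).

For $t\le T_*$ we have $h\approx\varepsilon$, and the scattering bound follows from Theorem 1. For $t\ge T_*$ we have $h\approx t^{-\alpha}$ and $D\lesssim h^2$. By (15),
$$P_cU(t)-e^{tA}U_+=P_c\Phi+P_c\vec w-\int_t^\infty e^{(t-t')A}P_c\big[(0,S)+\mathcal F\big]\,dt'.$$
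We estimate the terms in $\mathcal H^1$, using (22)–(24) and (29).

- The first two terms are $O(h^{2-2\delta_0})$.
- By Lemma 3, $\Xi$ and $Vw$ contribute $O(\|D^{1+c}\|_{L^2[t,\infty)})=O(h^{1+c})$.
- By the energy estimate, $G+\beta\eta_1^3$ contributes $O(\int_t^\infty D^{2-2\delta_0})$. Hölder's inequality on dyadic intervals bounds this by $O(h^{2-2N\delta_0})=O(h^{29/15})$.

Thus
$$P_cU(t)-e^{tA}U_+=-\int_t^\infty e^{(t-t')A}(0,S)\,dt'+O_{\mathcal H^1}(h^{1+c}).\tag{30}$$
The integral is $O(\|\rho\|_{L^2[t,\infty)})=O(h)$ by Lemma 3, and $P_dU=O(h)$. This proves (a).

### Proof of part (b)

Now $\rho=|z|^N\lesssim h^N$. By (26), for $t\ge0$,
$$D\lesssim\varepsilon k+h^N,\qquad k*D^{1+c}\lesssim\varepsilon k+h^{N+1/24}.$$
So (3) follows from (21).

To prove (2), put $J=\mathcal E/(2\lambda^2)=|z|^2(1+O(h))$. By (12) and (3),
$$\dot J=-\gamma|z|^{2N}+O\big(h^{2N+1/24}+h^{N+1}\langle t\rangle^{-3/4}+h^3\langle t\rangle^{-3/2}\big).$$
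The hypothesis gives $|z(0)|\gtrsim c_0\varepsilon$. Fix $c_1>0$, small depending on $c_0$. As long as $|z|\ge c_1h$,
$$\tfrac d{dt}J^{1-N}=(N-1)\gamma+O\big(h^{1/24}+h^{1-N}\langle t\rangle^{-3/4}+h^{3-2N}\langle t\rangle^{-3/2}\big).$$
Integrating and using $1+t\le h^{2-2N}$, we find
$$|z(t)|^{2-2N}=|z(0)|^{2-2N}+(N-1)\gamma t+O(h^{2-2N+1/24}).$$
The main term is comparable to $h^{2-2N}$, with constants independent of $c_1$. For small $\varepsilon$ this improves $|z|\ge c_1h$ to $|z|\ge2c_1h$. By continuity the formula holds for all $t\ge0$, which proves (2).

For (4) it remains to bound the integral in (30) from below. Let $t\ge T_*$ and $\zeta=\mathbf 1_{[t,\infty)}z^N$. The $\mathcal H^1$ norm of that integral is comparable to
$$\big\|\hat\zeta(L)g+\overline{\hat\zeta}(-L)\bar g\big\|_2 .$$
The functions $g$ and $\bar g$ have the same spectral density $\langle\delta(L-\tau)g,g\rangle$. By (F3) and (H3), it is bounded, and it is bounded below on a fixed interval $\mathcal I\subset(1,\infty)$ centred at $\kappa$. By (2), $\|\hat\zeta\|_2\approx h(t)$. The identity (18) on $[t,\infty)$ and the bound (11) give
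$$\|\hat\zeta\|_{L^2(\mathbb R\setminus\mathcal I)}\lesssim h(t)^N+\|h^{N+1}\|_{L^2[t,\infty)}\lesssim h(t)^2.$$
Hence $\|\hat\zeta(L)g\|_2\gtrsim h$, while the second term is $O(h^2)$. With (30) this proves (4). ∎

**Remark.** In the setting of [LP] we have $N=2$, $g=P_c\phi_1^2$ and $P_c\Phi=(2|z|^2H^{-1}g,0)$. For $t\ge\varepsilon^{-2}$, (3) becomes
$$P_cU(t)=2\operatorname{Re}\big[z^2(1,2i\lambda)\mathcal R(2\lambda)g\big]+(2|z|^2H^{-1}g,0)+O_{W^{2,\infty}}(t^{-1-1/48}).$$
For $|\zeta|=1$, the function $\operatorname{Im}(\zeta\mathcal R(2\lambda)g)$ is not identically zero. Otherwise, applying $H-4\lambda^2$ would give $\zeta=\pm1$, and then $\operatorname{Im}\mathcal R(2\lambda)g=0$, contrary to (H3). So $\|P_cU(t)\|_{L^\infty}\approx t^{-1}$, which is the radiation rate found in [LP].
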